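\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{(A\arabic{assumption})}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Gn}{\mathbb G_n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Singular Fisher information and maximum likelihood:\\ Exact rates and limit laws in analytic models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hallin and Ley [\textit{Bernoulli} \textbf{20} (2014) 1432--1453] showed that Fisher singularities in univariate skew-symmetric families slow the estimation of skewness to the rate $n^{1/4}$, $n^{1/6}$ or $n^{1/8}$. Their analysis, like the general theory behind it, concerns identifiable models whose information matrix loses a single rank. We treat singularities of any rank, with or without identifiability, in the interior or on the boundary. In an analytic model with a compact subanalytic parameter space, and under moment conditions only, every identified, continuous, subanalytic function of the maximum likelihood estimator has a stochastic expansion, to any order, in fractional powers of $n$. Unless its error is smaller than every power of $n$, it therefore has an exact rate $n^r$, with $r$ rational, and a nondegenerate limit law. The proof applies resolution of singularities to the likelihood equations, with $n^{-1/2}$ as an extra variable. We deduce confidence regions that require no knowledge of the singularity. We also obtain the limit law of the estimator in the multivariate extended skew-normal family at normality, and an exact rate and a limit law for overfitted Gaussian location--scale mixtures.
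\end{abstract}

\section{Introduction}

A univariate \emph{skew-symmetric} family (Azzalini and Capitanio \cite{AC03}) has densities
\begin{equation}\label{ss}
x\mapsto 2\sigma^{-1}f(z)\Pi(z,\delta),\qquad z=(x-\mu)/\sigma,
\end{equation}
where $f$ is a symmetric density and the skewing function $\Pi$ equals $1/2$ at $\delta=0$. The choice $f=\phi$, $\Pi(z,\delta)=\Phi(\delta z)$ gives the skew-normal family of Azzalini \cite{A85}, who noticed that its Fisher information is singular at $\delta=0$. The maximum likelihood estimator (MLE) of $\delta$ then converges at rate $n^{1/6}$; see Chiogna \cite{C05}. Ley and Paindaveine \cite{LP10} and Hallin and Ley \cite{HL12} determined which skew-symmetric families are singular. Hallin and Ley \cite{HL14} went on to show, by successive reparametrizations, that a singularity in (\ref{ss}) leads to one of the rates $n^{1/4}$, $n^{1/6}$ and $n^{1/8}$.

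Behind these results lies a question that is not specific to skewness: \emph{what replaces the root-$n$ asymptotic normality of the MLE when Fisher information is singular?} Rotnitzky \textit{et al.}\ \cite{Ro00} answered it for identifiable models whose information matrix loses one rank. These restrictions already fail for the closest relatives of (\ref{ss}). The $k$-variate skew-normal family loses $k$ ranks, while the extended skew-normal family and overfitted mixtures lose identifiability.

Beyond that case, the general results known to us concern the likelihood and the fitted density. Dacunha-Castelle and Gassiat \cite{DG99}, Liu and Shao \cite{LS03} and Drton \cite{D09} obtain limits of likelihood ratios from tangent cones. Watanabe \cite{W09}, who brought resolution of singularities into statistics, obtains the asymptotics of the maximized likelihood, the Kullback--Leibler loss and Bayesian quantities in analytic models. Amengual, Bei and Sentana \cite{ABS20} use higher-order derivatives to construct tests when several ranks are lost.

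The estimator itself has been studied one class of models at a time. For mixtures, Chen \cite{Ch95} and Ho and Nguyen \cite{HN16,HN19} give bounds on rates, and Zhang and Zhang \cite{ZZ26} have recently found the exponent in the bound for Gaussian location--scale mixtures. Le \textit{et al.}\ \cite{LPRH26} have just obtained a limit law for the Wasserstein error under second-order strong identifiability. They point out that Gaussian location--scale mixtures fall outside their analysis.

The difficulty is that the estimator need not be a function of the limiting likelihood process. Different local parameters may give the same leading term of the log-likelihood, and the choice between them is then made by terms that vanish in the limit. In \cite{Ro00}, only a sign is chosen in this way. In general, whole manifolds of parameters may be tied, through an unknown number of orders.

Our aim is to answer the question for all analytic models. Let $\hat\theta_n$ be the MLE over a compact subanalytic set, and let $\psi$ be an identified, continuous, subanalytic quantity of interest, with true value $\psi_0$. We prove that, for every $T>0$,
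\begin{equation}\label{exp}
\psi(\hat\theta_n)=\psi_0+\sum_{1\le j\le 2qT}n^{-j/(2q)}A_j(G_n)+o_P(n^{-T}).
\end{equation}
Here $q$ is an integer, $G_n$ is an empirical process with Gaussian limit $G$, and the $A_j$ are fixed functions, analytic on an open set that contains $G$ almost surely. Consequently, unless the error is $o_P(n^{-T})$ for all $T$, there is a rational $r>0$ such that
\begin{equation}\label{lim}
n^r\{\psi(\hat\theta_n)-\psi_0\}\Rightarrow L,\qquad \Pr(L\ne0)>0.
\end{equation}
Logarithmic factors, irrational exponents and oscillation along subsequences are thus impossible. Nothing is assumed about the rank of the information or about linear relations among higher derivatives.

Instead of reparametrizing $\theta$, we reparametrize the pair $(\theta,n^{-1/2})$. One such change of variables, which does not depend on the data, makes the likelihood equations nonsingular for almost every value of $G$. The idea of viewing critical equations as a generic section of a vector bundle on a resolution comes from work on the maximum likelihood degree (Catanese \textit{et al.}\ \cite{CHKS06}). Generic finite-dimensional perturbations of optimization problems are studied by Bolte, Daniilidis and Lewis \cite{BDL11} and by Maxim, Rodriguez and Wang \cite{MRW22}.

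Section~\ref{sec2} describes the models. Section~\ref{sec3} removes the singularity from the likelihood equations. Section~\ref{sec4} proves (\ref{exp}) and (\ref{lim}) and constructs confidence regions. Section~\ref{sec5} contains examples, and Section~\ref{sec6} comments on the value of the rate and on the scope of the results.

\section{Singular models}\label{sec2}

\subsection{Notation and assumptions}

Let $X_1,\ldots,X_n$ be i.i.d.\ with law $P$ and empirical measure $P_n$. We write $Pf=\int f\,dP$ and $\|\cdot\|_k$ for the norm of $L^k=L^k(P)$. Positive constants $c$ and $C$ may change from line to line. Holomorphic functions are always taken to be real at real points.

The parameter space $\Theta\subset\R^d$ is compact and \emph{subanalytic}. Compact sets described by finitely many analytic equalities and inequalities are of this kind, as are their analytic images. A function is subanalytic if its graph is. We use the elementary properties of these sets, the curve selection lemma, and three results from Bierstone and Milman \cite{BM88}.
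\begin{itemize}
\item[(S1)] A compact subanalytic set of dimension $k$ is the image, under an analytic map, of a compact $k$-dimensional real analytic manifold without boundary (their Theorem~0.1).
\item[(S2)] Let $F_1,\ldots,F_p$ be analytic functions, none identically zero, on a connected real analytic manifold $Y$. There is a proper surjective analytic map $\pi:\tilde Y\to Y$, from a manifold of the same dimension, with the following property. Each point of $\tilde Y$ is the centre of coordinates in which every $F_i\circ\pi$ is a monomial times a \emph{unit} (a nonvanishing analytic function), and these monomials are totally ordered by divisibility. (Apply their Corollary~4.9 to the product of the $F_i$ and their nonzero differences, and then their Lemma~4.7.)
\item[(S3)] If $F_1,F_2$ are continuous subanalytic functions on a compact set and $F_2$ vanishes wherever $F_1$ does, then $|F_2|\le C|F_1|^\beta$ for some $\beta>0$ (\L ojasiewicz's inequality, their Theorem~6.4).
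\end{itemize}

The criterion $\ell_\theta(x)$ is measurable in $x$ and continuous in $\theta$, and $\Lambda:=\sup_\theta|\ell_\theta|$ is in $L^1$. The estimator $\hat\theta_n$ is any measurable maximizer of $P_n\ell_\theta$ over $\Theta$. Put
\[
M(\theta):=P\ell_\theta,\qquad M_0:=\max M,\qquad \Theta_0:=\{M=M_0\},\qquad d_0(\theta):=\operatorname{dist}(\theta,\Theta_0).
\]
The uniform law of large numbers gives $d_0(\hat\theta_n)\to0$ almost surely. Our proofs use the following three assumptions.

\begin{assumption}\label{A1}
There are $c_0,m>0$ such that $M(\theta)\le M_0-c_0\,d_0(\theta)^m$ on $\Theta$.
\end{assumption}

\begin{assumption}\label{A2}
For every integer $K\ge1$ there are an open set $U\subset\C^d$ containing $\Theta_0$, a function $\ell^K_\theta(x)$ measurable in $x$ and holomorphic in $\theta\in U$, and $B_K\in L^2$ such that, almost surely,
\[
|\ell^K_\theta|\le B_K\quad\text{for all }\theta\in U,\qquad
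|\ell_\theta-\ell^K_\theta|\le B_K\,d_0(\theta)^K\quad\text{for all }\theta\in\Theta\cap U.
\]
\end{assumption}

\begin{assumption}\label{A3}
The map $\psi:\Theta\to\R^{d'}$ is continuous, subanalytic and equal to a constant $\psi_0$ on $\Theta_0$. For some $\beta>0$ and all $\theta,\theta'$ near $\Theta_0$,
$|\psi(\theta)-\psi(\theta')|\le C\|\ell_\theta-\ell_{\theta'}\|_2^\beta$.
\end{assumption}

Assumption \ref{A2} is weaker than analyticity of $\ell$, and the difference matters. The radius of convergence of $\delta\mapsto\log\Phi(\delta z)$ at $0$ is of order $1/|z|$. The skew-normal log-likelihood therefore has no holomorphic extension to a neighbourhood independent of the observation.

\subsection{Three classes of models}\label{classes}

We now check that the assumptions hold in analytic models, whatever the singularity. Call $\psi$ \emph{admissible} if it is continuous, subanalytic, constant on $\Theta_0$, and \emph{identified}, in the sense that $\psi(\theta)=\psi(\theta')$ whenever $\ell_\theta=\ell_{\theta'}$ almost surely. Examples are $\psi(\theta)=\theta$ in an identifiable model, and the Wasserstein distance to the true mixing measure in a mixture model whose mixing measure is identifiable.

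\medskip\noindent\textit{Class (a): analytic criteria.} Here $\ell_\theta$ extends holomorphically to a complex neighbourhood of $\Theta_0$, with an envelope in $L^2$. The model may be misspecified, and $\ell$ need not be a log-likelihood.

Assumption \ref{A2} holds with $\ell^K=\ell$. The functions $M(\theta)$ and $\|\ell_\theta-\ell_{\theta'}\|_2^2$ are analytic near $\Theta_0$, so $\Theta_0$ and $d_0$ are subanalytic. Then (S3) gives \ref{A3}, and gives \ref{A1} near $\Theta_0$. By compactness, \ref{A1} extends to $\Theta$.

\medskip
In the other two classes, $(p_\theta)$ is a family of positive densities, $P$ has density $p_{\theta_0}$, and
\[
u_\theta:=p_\theta/p_{\theta_0}-1,\qquad \ell_\theta:=\log(1+u_\theta).
\]
Thus $\Theta_0$ consists of the parameters that represent $P$. By continuity in $\theta$, both $u$ and $\ell$ vanish identically on $\Theta_0$, almost surely. In both classes $\|u_\theta\|_2$ is bounded near $\Theta_0$. There, the inequalities of Pinsker and Cauchy--Schwarz give
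\begin{equation}\label{pinsker}
M(\theta)\le-\tfrac12\|u_\theta\|_1^2,\qquad \|u_\theta-u_{\theta'}\|_1\le C\|\ell_\theta-\ell_{\theta'}\|_2 .
\end{equation}

\noindent\textit{Class (b): analytic densities.} Here $\Lambda\in L^4$ and, for every $k<\infty$, $u_\theta$ extends holomorphically to a complex neighbourhood of $\Theta_0$, with an envelope $B\in L^k$. The neighbourhood may depend on $k$.

Take $k=4K$ and $\ell^K_\theta=\sum_{1\le j<K}(-1)^{j-1}u_\theta^j/j$. Treating $|u_\theta|\le1/2$ and $|u_\theta|>1/2$ separately, we find
\begin{equation}\label{log}
|\ell_\theta-\ell_\theta^K|\le C|u_\theta|^K(1+\Lambda).
\end{equation}
Cauchy's estimates give $|u_\theta|\le CB\,d_0(\theta)$ near $\Theta_0$, and \ref{A2} follows. Next, $\|u_\theta-u_{\theta'}\|_2^2$ is analytic. By (S3), $d_0(\theta)$ is bounded by a multiple of a power of $\|u_\theta\|_2$, and $|\psi(\theta)-\psi(\theta')|$ by a multiple of a power of $\|u_\theta-u_{\theta'}\|_2$. Since $\|f\|_2^4\le\|f\|_1\|f\|_3^3$, these $L^2$ norms can be replaced by $L^1$ norms. Now (\ref{pinsker}) yields \ref{A1} and \ref{A3}.

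\medskip\noindent\textit{Class (c): smooth identifiable densities.} Here $\Theta_0=\{\theta_0\}$ and $\ell_\theta$ is infinitely differentiable on a ball around $\theta_0$, each derivative having an $L^2$ envelope on some neighbourhood of $\theta_0$. Near $\theta_0$, the norms $\|u_\theta\|_2$ are bounded and $\|u_\theta-u_{\theta'}\|_1\ge c|\theta-\theta'|^{m'}$ for some $m'>0$.

Taylor polynomials give \ref{A2}. By (S3), a continuous subanalytic $\psi$ is H\"older continuous. Hence (\ref{pinsker}) gives \ref{A1} and \ref{A3}.

\medskip
We record the outcome.

\begin{proposition}\label{prop}
In each of the classes \textup{(a)}, \textup{(b)} and \textup{(c)}, the set $\Theta_0$ is subanalytic, and Assumptions \textup{\ref{A1}--\ref{A3}} hold for every admissible $\psi$.
\end{proposition}

\section{Removing the singularity from the likelihood equations}\label{sec3}

For an analytic criterion, $P_n\ell=M+n^{-1/2}G_n$, where $G_n$ is an asymptotically Gaussian analytic function. This section studies the maximizers of $M+\eps g$ as $\eps\downarrow0$. The goal is to write them as power series in a root of $\eps$, \emph{locally uniformly in $g$}. That uniformity will allow us to substitute $G_n$ for $g$.

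The simplest case shows the method. For $M=-\delta^{2k}/2$ and $g=Z\delta^k$, the likelihood equation is $-\delta^{2k-1}+\eps Z\delta^{k-1}=0$. Substituting $\delta=z_1$, $\eps=z_1^kz_2$ and dividing by $z_1^{2k-1}$ leaves the nonsingular equation $Zz_2=1$. The root $\delta=0$, lost in the division, lies in a set of lower dimension and is handled separately.

\subsection{Gaussian perturbations of an analytic criterion}\label{gauss}

Throughout this section, $\Theta$ is any nonempty compact subanalytic set and $M$ is any holomorphic function on a complex neighbourhood $U$ of $\Theta$. Let $\E$ be a separable real Hilbert space of holomorphic functions on $U$, whose norm controls the supremum norm on each compact subset of $U$. Let $\gamma$ be the law of $\sum_i\sigma_iZ_ie_i$. Here $(e_i)$ is a finite or infinite orthonormal basis of $\E$, the $Z_i$ are independent standard normal, $\sigma_i>0$ and $\sum\sigma_i^2<\infty$.

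A map on an open subset of $\R^k\times\E$ is \emph{analytic} if it extends locally to a bounded holomorphic map on the complexification. The evaluation $(\theta,g)\mapsto g(\theta)$ is analytic, and the implicit function theorem holds for analytic maps.

Let $\E_N$ be the span of the $e_i$ with $i\le N$. By Fubini's theorem,
\begin{equation}\label{slice}
\text{a Borel set that meets every translate of $\E_N$ in a Lebesgue-null set is $\gamma$-null.}
\end{equation}
It follows that \emph{an analytic function on an open ball $V\subset\E$, if not identically zero, has a $\gamma$-null zero set}. Indeed, suppose that it has no zero in some ball $V'\subset V$. The sets $V\cap(V'+\E_N)$ increase to $V$. Each nonempty slice of such a set by a translate of $\E_N$ is convex and meets $V'$. The zeros in that slice are therefore Lebesgue-null, and (\ref{slice}) applies.

A \emph{branch} at $g_0\in\E$ is an analytic map $(s,g)\mapsto\vartheta(s,g)$ with values in $\Theta$, defined on $(-s_0,s_0)\times V$ for some $s_0>0$ and some open ball $V$ centred at $g_0$. The next two subsections prove the following claim.
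\begin{itemize}
\item[(C)] \emph{There is an integer $q\ge1$ such that $\gamma$-almost every $g_0$ has finitely many branches $\vartheta_j$ with this property: for all $(s,g)$ near $(0,g_0)$ with $s>0$, at least one of the points $\vartheta_j(s,g)$ maximizes $M+s^qg$ over $\Theta$.}
\end{itemize}
If (C) holds for $q$, it holds for every multiple of $q$.

\subsection{Towards nonsingular equations: Resolution}\label{resolution}

We argue by induction on $k=\dim\Theta$. If $k=0$, then $\Theta$ is finite and constant branches suffice.

Let $k\ge1$, and write $\Theta=\varphi(\mathcal N)$ as in (S1). Cover $\mathcal N$ by finitely many closed coordinate cubes $Q'$, each contained in an open cube $Q$ whose closure lies in the same chart. It suffices to treat one cube. That is, we seek branches one of which is a maximizer whenever $\varphi(Q')$ contains a maximizer.

For $y\in Q$, write $M(y)$ and $g(y)$ for $M(\varphi(y))$ and $g(\varphi(y))$. On $Y:=Q\times(-1,1)$, define
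\[
\omega_v(y,\eps):=\lambda\nabla M(y)+\eps\nabla g(y)\in\R^k,\qquad v=(\lambda,g)\in\R\times\E .
\]
If $\varphi(y)$ maximizes $M+\eps g$, then $y$ is a critical point, so the \emph{likelihood equations} $\omega_{(1,g)}(y,\eps)=0$ hold. Boundary points of $\Theta$ need no special treatment, because $\mathcal N$ has no boundary.

Let $\rho$ be the largest rank of the linear map $v\mapsto\omega_v(y,\eps)$ over $Y$. If $\rho=0$, all our functions are constant on $Q$ and one constant branch suffices. Suppose that $\rho\ge1$. For fixed $y$, the rank is the same for all $\eps\ne0$, and is no larger at $\eps=0$. Let $S$ be the set of $y\in Q'$ at which this common rank is less than $\rho$.

Consider all $\rho\times\rho$ minors of all matrices $(\omega_{v_1},\ldots,\omega_{v_\rho})$. The ring of germs of analytic functions on the compact box $\overline Y$ is Noetherian (Frisch \cite{F67}). Hence finitely many nonzero minors $\Delta_1,\ldots,\Delta_p$ generate an ideal that contains all the others. In particular,
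\[
S=\{y\in Q':\Delta_1(y,1/2)=\cdots=\Delta_p(y,1/2)=0\},
\]
and $\varphi(S)$ is a compact subanalytic set of dimension less than $k$. The induction hypothesis, applied to $\varphi(S)$, supplies the required branches when that set contains a maximizer. It remains to deal with maximizers $\varphi(y)$ with $y\in Q'\setminus S$.

Apply (S2) to the functions $\eps,\Delta_1,\ldots,\Delta_p$ on $Y$. Each point of $\tilde Y$ is the centre of a coordinate cube $D$, with coordinates $z=(z_1,\ldots,z_{k+1})$, on which
\begin{equation}\label{mono}
\eps\circ\pi=\text{unit}\times\prod_i z_i^{\alpha_i}.
\end{equation}
Moreover, for one of the $\Delta_i$, say $\Delta$, the function $\Delta\circ\pi$ is a monomial times a unit and divides the pull-back of every minor at the centre of $D$. Let $v_1,\ldots,v_\rho$ index the columns of $\Delta$. Let $\Delta^{(i)}_v$ be the minor obtained from $\Delta$ on replacing $v_i$ by $v$, and put
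\[
a_i(v,z):=\Delta_v^{(i)}(\pi(z))/\Delta(\pi(z)).
\]

These quotients are linear in $v$, and they are jointly analytic once $D$ is small enough. To see this, choose a closed polydisc, independent of $v$, near which the denominator is a monomial times a zero-free holomorphic function and the numerators are holomorphic and bounded by $C\|v\|$. The Taylor series of each numerator is divisible by the monomial. The quotient is thus holomorphic on the polydisc, and is bounded by $C\|v\|$ by the maximum principle.

The rank never exceeds $\rho$. Cramer's rule therefore gives
\begin{equation}\label{cramer}
\omega_v(\pi(z))=\sum_{i=1}^\rho a_i(v,z)\,\omega_{v_i}(\pi(z)),\qquad a_i(v_j,z)=\mathbf 1\{i=j\},
\end{equation}
first where $\Delta\circ\pi\ne0$, and then on all of $D$ by continuity. Set $a(g,z):=(a_i((1,g),z))_{i\le\rho}$, which is affine in $g$. The \emph{reduced equations} $a(g,z)=0$ have two properties.
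\begin{itemize}
\item[(R1)] They imply the likelihood equations at $(y,\eps)=\pi(z)$. The converse holds if $y\in Q'\setminus S$ and $\eps\ne0$.
\item[(R2)] At every solution, the linear map $\partial_ga:\E\to\R^\rho$ is onto.
\end{itemize}
The first part of (R1) is clear from (\ref{cramer}). For the converse, the vectors $\omega_v(y,\eps)$ span a space of dimension $\rho$, so by (\ref{cramer}) the $\omega_{v_i}(y,\eps)$ are linearly independent. For (R2), the map $v\mapsto(a_i(v,z))_i$ is onto by (\ref{cramer}). At a solution it annihilates $(1,g)$, so it remains onto when restricted to $\{0\}\times\E$. Note that (R2) also holds over $\eps=0$, where the original equations degenerate.

\subsection{Towards nonsingular equations: Transversality}\label{transversality}

Since $\pi$ is proper, $\mathcal K:=\pi^{-1}(Q'\times\{0\})$ is compact. Fix finitely many cubes $D$ as above that cover $\mathcal K$. For a set $J$ of indices, write $\alpha_J=\sum_{i\in J}\alpha_i$. Let $q$ be a common multiple of all the nonzero $\alpha_J$ from these cubes and of the integer attached to $\varphi(S)$. None of these choices depends on $g$.

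For each set $I$ of indices, let $D_I=\{z\in D:z_i=0\text{ for }i\in I\}$. We first show that, for $\gamma$-almost every $g_0$,
\begin{equation}\label{regular}
0\text{ is a regular value of the restriction of }a(g_0,\cdot)\text{ to }D_I,\text{ for every $D$ and $I$.}
\end{equation}
Let $D^N$ be the open set of $z\in D$ at which $\partial_ga$ maps $\E_N$ onto $\R^\rho$. By (R2), every solution lies in some $D^N$. On the product of a translate of $\E_N$ with $D_I\cap D^N$, the map $a$ is a submersion. By the parametric transversality theorem \cite[Chapter~2]{GP74}, $0$ is a regular value of $a(g,\cdot)$ on $D_I\cap D^N$ for Lebesgue-almost every $g$ in that translate. The set of exceptional $g\in\E$ is the projection of a closed set along a $\sigma$-compact space, so it is Borel. Now (\ref{slice}) and a countable union give (\ref{regular}).

Fix such a $g_0$, and a point $z^0\in\mathcal K\cap D$. If $a(g_0,z^0)\ne0$, the reduced equations have no solution near $(g_0,z^0)$. Suppose that $a(g_0,z^0)=0$, and put
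\[
I=\{i:z_i^0=0\},\qquad J=\{i\in I:\alpha_i>0\}.
\]
The set $J$ is nonempty because $\eps=0$ at $z^0$. After multiplying one coordinate $z_i$, $i\in J$, by a positive unit, we have $\eps\circ\pi=\pm\prod_{i\in J}z_i^{\alpha_i}$ near $z^0$.

By (\ref{regular}), there are $\rho$ coordinates outside $I$ with respect to which the Jacobian of $a$ is invertible at $(g_0,z^0)$. Let $w$ collect the remaining coordinates, which include all $z_i$ with $i\in I$, and let $w^0$ be its value at $z^0$. By the implicit function theorem, the solutions near $(g_0,z^0)$ form an analytic graph $z=z(g,w)$, where $g$ ranges over a ball and $w$ over an open cube centred at $w^0$.

Fix $g$, and write $(y,\eps)=\pi(z(g,w))$. By (R1), as functions of $w$,
\begin{equation}\label{envelope}
d\{M(y)+\eps g(y)\}=g(y)\,d\eps .
\end{equation}
The criterion is therefore constant along any smooth path in the cube on which $\eps$ is constant.

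Take $w$ with $\eps=s^q$, $s>0$. Define $w^*$ by
\begin{equation}\label{diag}
z_i^*=\operatorname{sign}(z_i)\,s^{q/\alpha_J}\quad(i\in J),
\end{equation}
its other coordinates being those of $w^0$. The number $s^{q/\alpha_J}$ is a weighted geometric mean of the $|z_i|$, $i\in J$, so $w^*$ lies in the cube. Join $w$ to $w^*$ by interpolating linearly in $\log|z_i|$ for $i\in J$, and linearly in the other coordinates. This path stays in the cube and keeps $\eps=s^q$. By (\ref{envelope}), the criterion has the same value at $w$ and at $w^*$.

For each choice of signs in (\ref{diag}), $w^*$ is a polynomial in $s$. The corresponding point $\varphi(y)$ is thus an analytic function of $(s,g)$, that is, a branch. So every solution near $(g_0,z^0)$ with $\eps=s^q>0$ gives the same value of the criterion as one of finitely many branches.

Finitely many of the neighbourhoods just constructed cover $\mathcal K$. By properness, they also cover $\pi^{-1}(Q'\times[0,\eps_0])$ for some $\eps_0>0$. Now let $g$ be near $g_0$, let $s>0$ be small, and let $\varphi(y)$, with $y\in Q'\setminus S$, maximize $M+s^qg$. Since $\pi$ is onto, $(y,s^q)=\pi(z)$ for some $z$ in one of these neighbourhoods. By (R1), $z$ solves the reduced equations. One of our branches therefore attains the maximum. This completes the induction and proves (C).

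\subsection{The maximizer as a power series}

It remains to select a single branch, and to control points that almost maximize the criterion.

Let $V$ be a ball on which (C) holds for $0<s<s_0$, and let $F_j(s,g)$ be the value of $M+s^qg$ at $\vartheta_j(s,g)$. Each difference $F_i-F_j$ is either identically zero or of the form $s^lH(s,g)$, with $H$ analytic and $H(0,\cdot)\not\equiv0$ on $V$. By Section~\ref{gauss}, none of these functions $H(0,\cdot)$ vanishes at $g_1$, for almost every $g_1\in V$. The ordering of the $F_j$ is then fixed for $(s,g)$ near $(0,g_1)$ with $s>0$. Hence a single branch at $g_1$ is \emph{maximizing}, in the sense that it maximizes $M+s^qg$ at every point of its domain with $s>0$.

Let $\cO$ be the set of all points of $\E$ that have a maximizing branch. It is open. Countably many balls $V$ cover almost all of $\E$, so $\gamma(\cO)=1$. It is also a cone: if $\vartheta$ is maximizing at $g_0$ and $\lambda>0$, then
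\begin{equation}\label{scale}
(s,g)\mapsto\vartheta(\lambda^{1/q}s,g/\lambda)
\end{equation}
is maximizing at $\lambda g_0$.

Let $\vartheta$ be a maximizing branch, with value $F(s,g)$. Suppose that, at some $\theta\in\Theta$, the function $M+s^qg$ falls short of its maximum by at most $\eta\le1$. For small $h\in\E$, evaluating $M+s^q(g+h)$ at $\theta$ gives
\[
F(s,g+h)\ge F(s,g)-\eta+s^qh(\theta).
\]
The case $\theta=\vartheta(s,g)$, $\eta=0$ shows that the derivative of $F$ in the direction $h$ is $s^qh(\vartheta(s,g))$. Since $F$ is analytic across $s=0$, its second derivative in $g$ is bounded near $(0,g_0)$. After shrinking the domain, we get
\[
s^q\{h(\theta)-h(\vartheta(s,g))\}\le\eta+C\|h\|^2\qquad\text{for }\|h\|\le c.
\]
Take $\|h\|=c\sqrt\eta$, or let $h\to0$ if $\eta=0$. This bounds the second term in (\ref{stable}) below. The bound on the first term follows, because the values of $M+s^qg$ at the two points differ by at most $\eta$. We have proved the following result.

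\begin{theorem}\label{core}
In the setting of Section~\ref{gauss}, there are an integer $q\ge1$ and an open cone $\cO\subset\E$, with $\gamma(\cO)=1$, such that each $g_0\in\cO$ has a branch $\vartheta:(-s_0,s_0)\times V\to\Theta$ and a constant $C$ with the following properties. For all $0<s<s_0$ and $g\in V$:
\begin{itemize}
\item[\textup{(i)}] $\vartheta=\vartheta(s,g)$ maximizes $M+s^qg$ over $\Theta$;
\item[\textup{(ii)}] if $\theta\in\Theta$ falls short of that maximum by at most $\eta\in[0,1]$, then
\begin{equation}\label{stable}
|M(\theta)-M(\vartheta)|+s^q\sup_{h\in\E,\ \|h\|\le1}|h(\theta)-h(\vartheta)|\le C\sqrt\eta .
\end{equation}
\end{itemize}
\end{theorem}

The exponent $1/2$ in (\ref{stable}) does not depend on the singularity. This is what will allow us to replace $\ell$ by $\ell^K$ with $K$ large.

\section{Rates and limit laws}\label{sec4}

\subsection{Stochastic expansions to any order}\label{expansions}

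We return to the setting of Section~\ref{sec2} and assume \ref{A1}--\ref{A3}. Given $T>0$, choose an integer $K$ with
\begin{equation}\label{K}
\beta\{K/(2m)-1\}>2T .
\end{equation}
We may take $U$ bounded and $B_K\ge1$ in \ref{A2}. Put $M^K(\theta)=P\ell^K_\theta$, and let $\chi_x$ be the function $\theta\mapsto\ell^K_\theta(x)-M^K(\theta)$. Then $\chi_{X_1}$ is a centred, square integrable random element of the real Hilbert space of square integrable holomorphic functions on $U$.

Let $\E$ be the closed span of the eigenvectors of its covariance operator that have positive eigenvalues. Almost surely $\chi_{X_1}\in\E$. The central limit theorem in Hilbert space gives
\[
G_n:=n^{-1/2}\sum_{i=1}^n\chi_{X_i}\Rightarrow G\quad\text{in }\E,
\]
where the law $\gamma$ of $G$ is as in Section~\ref{gauss}. Moreover, $P_n\ell^K=M^K+n^{-1/2}G_n$.

Let $\Theta'\subset U$ be a compact subanalytic neighbourhood of $\Theta_0$ in $\Theta$, obtained by intersecting $\Theta$ with a finite union of small closed balls. Since $K>m$, we can choose it so that \ref{A3} and the inequality $\|B_K\|_1d_0^K\le c_0d_0^m/4$ hold on $\Theta'$. Apply Theorem~\ref{core} to $M^K$ on the graph of $\psi$ over $\Theta'$, regarding all functions as constant in the extra coordinates. We obtain $q$, $\cO$ and branches $\vartheta$, maximizing over $\Theta'$, for which $\psi\circ\vartheta$ is analytic as well.

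We first locate the maximizers roughly. We have $M^K=M_0$ on $\Theta_0$ and $M^K\le M_0-3c_0d_0^m/4$ on $\Theta'$. Comparison with a point of $\Theta_0$ shows that every maximizer $\theta$ of $M^K+\eps g$ over $\Theta'$ satisfies
\begin{equation}\label{rough}
d_0(\theta)^m\le C\eps\|g\|.
\end{equation}
The event $\mathcal E_n=\{\hat\theta_n\in\Theta',\ P_nB_K\le2\|B_K\|_1\}$ has probability tending to one. On $\mathcal E_n$,
\begin{equation}\label{trunc}
|P_n\ell_\theta-P_n\ell^K_\theta|\le2\|B_K\|_1d_0(\theta)^K\le c_0d_0(\theta)^m/2\qquad(\theta\in\Theta').
\end{equation}
The same comparison then shows that $\hat\theta_n$ satisfies (\ref{rough}), with $\eps=n^{-1/2}$ and $g=G_n$.

Now fix a maximizing branch on a ball $V$. Let $g\in V$, let $\eps=s^q$ be small, and write $\vartheta=\vartheta(s,g)$. Suppose that $\theta\in\Theta'$ satisfies (\ref{rough}) and falls short of the maximum of $M^K+\eps g$ by at most $C\eps^{K/m}$. By \ref{A2}, (\ref{rough}) and (\ref{stable}), for almost every $x$,
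\begin{align*}
|\ell_\theta(x)-\ell_\vartheta(x)|
&\le CB_K(x)\eps^{K/m}+|M^K(\theta)-M^K(\vartheta)|+|\chi_x(\theta)-\chi_x(\vartheta)|\\
&\le C\{B_K(x)+\|\chi_x\|\}\,\eps^{K/(2m)-1}.
\end{align*}
Taking $L^2$ norms and using \ref{A3} and (\ref{K}), we obtain
\begin{equation}\label{close}
\psi(\theta)=\psi(\vartheta(s,g))+o(s^{2qT}),
\end{equation}
uniformly in $g\in V$ and in all such $\theta$.

We use (\ref{close}) twice. First, take for $\theta$ the value of another maximizing branch. For $j\le2qT$, it follows that the coefficient $A_j(g)$ of $s^j$ in $\psi(\vartheta(s,g))$ does not depend on the branch. Thus $A_j$ is a well-defined analytic function on $\cO$; we set it to zero elsewhere. By (\ref{rough}), $A_0=\psi_0$ on $\cO$. By (\ref{scale}), $A_j(\lambda g)=\lambda^{j/q}A_j(g)$ for $\lambda>0$.

Second, take $\theta=\hat\theta_n$, $g=G_n$ and $s=n^{-1/(2q)}$, on the event $\mathcal E_n\cap\{G_n\in V\}$. The required bound on the shortfall follows from (\ref{trunc}) and (\ref{rough}), applied at $\hat\theta_n$ and at $\vartheta$. If $V$ is small enough, the Taylor expansion of $\psi\circ\vartheta$ in $s$ is uniform over $V$. Hence (\ref{exp}) holds on this event, with a remainder bounded by a deterministic $o(n^{-T})$.

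Finally, for any $\eta>0$, finitely many such balls $V$ have a union of $\gamma$-measure greater than $1-\eta$. This union is open, so it contains $G_n$ with probability greater than $1-\eta$ for large $n$. This proves (\ref{exp}).

In class (a) we can say more. There $\ell^K=\ell$, so nothing depends on $T$, and $\hat\theta_n$ has no shortfall. Then (\ref{stable}) with $\eta=0$ gives $\ell_{\hat\theta_n}=\ell_\vartheta$ almost everywhere, and (\ref{close}) holds without a remainder. These findings make up our first main theorem.

\begin{theorem}\label{thmexp}
Let Assumptions \textup{\ref{A1}--\ref{A3}} hold.
\begin{itemize}
\item[\textup{(i)}] For every $T>0$, with $G_n\Rightarrow G$ as above, there is an integer $q\ge1$ such that
\[
\psi(\hat\theta_n)=\psi_0+\sum_{1\le j\le2qT}n^{-j/(2q)}A_j(G_n)+o_P(n^{-T}).
\]
The functions $A_j$ are analytic on an open cone that contains $G$ almost surely, and $A_j$ is positively homogeneous of degree $j/q$.
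\item[\textup{(ii)}] In class \textup{(a)}, $G_n$, $q$ and the $A_j$ can be chosen independently of $T$. With probability tending to one, all maximizers of $P_n\ell_\theta$ define the same element $\ell_\theta$ of $L^2$, and the series $\psi_0+\sum_{j\ge1}n^{-j/(2q)}A_j(G_n)$ converges and equals $\psi(\hat\theta_n)$.
\end{itemize}
\end{theorem}

\subsection{Exact rates: The first nonzero term}

If the $A_j$ with $1\le j\le2qT$ vanish identically for every $T$, the error is smaller than every power of $n$. Otherwise, fix a $T$ for which they do not, and let $j\ge1$ be the first index with $A_j\not\equiv0$. The continuous mapping theorem gives
\[
n^r\{\psi(\hat\theta_n)-\psi_0\}\Rightarrow L:=A_j(G),\qquad r=j/(2q).
\]

Homogeneity determines the qualitative form of this law. For $0<t_1<t_2$, the set $\{g\in\cO:t_1<|A_j(g)|<t_2\}$ is open and nonempty, so it has positive measure. Next, wherever $A_j(g)\ne0$, the derivative of $|A_j|$ in the direction $g$ equals $(j/q)|A_j(g)|\ne0$. The set $\{A_j\ne0\}$ is therefore covered by the open sets on which the derivative of $|A_j|$ along some $e_i$ is nonzero. On each of them, by (\ref{slice}), the inverse image under $|A_j|$ of a Lebesgue-null Borel set is $\gamma$-null. So the law of $|L|$ has a density on $(0,\infty)$.

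We now rule out errors smaller than every power of $n$ in the case of main interest. Consider class (b) or (c). Suppose that $\Theta_0$ is not open in $\Theta$ and that $\psi\ne\psi_0$ outside $\Theta_0$. By curve selection, there is an analytic arc with $\theta(0)\in\Theta_0$ and $\theta(t)\in\Theta\setminus\Theta_0$ for small $t>0$. By (S3) and \ref{A1}, $\|\ell_{\theta(t)}\|_2\ge|M(\theta(t))|\ge ct^{k'}$ for some $k'$. Use \ref{A2} with $K>k'$, and expand $\ell^K_{\theta(t)}$ in powers of $t$. This gives an integer $k\ge1$ and functions $\dot\ell\ne0$ and $B$ in $L^2$ such that
\[
|\ell_{\theta(t)}-t^k\dot\ell|\le Bt^{k+1}.
\]
The functions $t^{-k}u_{\theta(t)}$ are centred and tend to $\dot\ell$. They are bounded by $(|\dot\ell|+B)(2+|u_{\theta(t)}|)$, so they are uniformly integrable. Hence $P\dot\ell=0$. Taking $t=1/n$, we find
\[
P_n\ell_{\hat\theta_n}\ge n^{-k}(P_n\dot\ell-P_nB/n),
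\]
and the right-hand side exceeds $n^{-k-1}$ with probability tending to $1/2$.

On the other hand, $\ell$ vanishes on $\Theta_0$. So \ref{A2} and Cauchy's estimates give $|\ell_\theta|\le B'd_0(\theta)$ near $\Theta_0$, with $B'\in L^2$. Thus $d_0(\hat\theta_n)\ge n^{-k-2}$ with probability at least $1/2-o(1)$. By (S3), $|\psi-\psi_0|$ is at least a multiple of a power of $d_0$, so the error cannot be smaller than every power of $n$.

We have arrived at the answer to the question of the Introduction.

\begin{theorem}\label{main}
Let Assumptions \textup{\ref{A1}--\ref{A3}} hold; in particular, let the model belong to class \textup{(a)}, \textup{(b)} or \textup{(c)} and let $\psi$ be admissible. Then exactly one of the following occurs.
\begin{itemize}
\item[\textup{(i)}] There is a rational $r>0$ such that $n^r\{\psi(\hat\theta_n)-\psi_0\}\Rightarrow L$, with $\Pr(L\ne0)>0$. Apart from a possible atom at $0$, the law of $|L|$ is absolutely continuous, and it charges every open subinterval of $(0,\infty)$.
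\item[\textup{(ii)}] $\psi(\hat\theta_n)-\psi_0=o_P(n^{-T})$ for every $T$. In class \textup{(a)}, this means that $\psi(\hat\theta_n)=\psi_0$ with probability tending to one.
\end{itemize}
In classes \textup{(b)} and \textup{(c)}, case \textup{(i)} occurs whenever $\Theta_0$ is not open in $\Theta$ and $\psi\ne\psi_0$ outside $\Theta_0$.
\end{theorem}

In particular, in an identifiable model of class (b) or (c), at a nonisolated $\theta_0$, the sequence $n^r(\hat\theta_n-\theta_0)$ has a nondegenerate limit law for some rational $r$. Neither $r$ nor the law depends on which maximizer is chosen.

\subsection{Confidence regions when the singularity is unknown}

Because the rate is an exact power of $n$, it can be extrapolated from smaller samples. We use the idea of Bertail, Politis and Romano \cite{BPR99}, for which Theorem~\ref{main} provides the necessary limit theory.

Suppose that case (i) holds. Fix a level $p$ with $\Pr(L=0)<p<1$. The $p$-quantile $t_p$ of $|L|$ is positive and unique, and it is not an atom. For a block length $b$, compute the estimators $\hat\psi_{b,i}$ on $\lfloor n/b\rfloor$ disjoint blocks of the sample. Let $R_b$ be the empirical $p$-quantile of the distances $|\hat\psi_{b,i}-\psi(\hat\theta_n)|$.

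Let $b\to\infty$ and $b/n\to0$. The blocks are independent. So, for every $t>0$, the proportion of blocks with $b^r|\hat\psi_{b,i}-\psi_0|\le t$ tends in probability to $\Pr(|L|\le t)$. Also $b^r|\psi(\hat\theta_n)-\psi_0|\to0$ in probability. Hence $b^rR_b\to t_p$. With $b_1=\lfloor n^{1/3}\rfloor$ and $b_2=\lfloor n^{2/3}\rfloor$, we have $b_2^2/b_1\sim n$, and therefore $n^rR_{b_2}^2/R_{b_1}\to t_p$ in probability. Slutsky's lemma gives the following.

\begin{theorem}\label{conf}
In case \textup{(i)} of Theorem~\ref{main}, for every $p$ with $\Pr(L=0)<p<1$,
\[
\Pr\bigl(|\psi(\hat\theta_n)-\psi_0|\le R_{b_2}^2/R_{b_1}\bigr)\to p .
\]
\end{theorem}

The radius (taken to be infinite if $R_{b_1}=0$) is computed in the same way at regular and at singular points.

\section{Examples}\label{sec5}

The first example shows that the rate of the MLE can differ from the contiguity rate. In the second, a vanishing term of the log-likelihood determines the limit law. The third treats the case left aside in \cite{LPRH26}.

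\subsection{Consistency rates and contiguity rates}\label{toy}

Let $X$ be bivariate normal with identity covariance and mean $(\theta_1^3,\ \theta_1^2\theta_2+\theta_2^5)$, where $\theta\in[-1,1]^2$ and $\theta_0=0$. The model is identifiable and analytic. With probability tending to one, the MLE equates this mean with the sample mean. Solving the two equations gives
\[
n^{1/6}\hat\theta_n\Rightarrow\bigl(Z_1^{1/3},\ Z_2|Z_1|^{-2/3}\bigr),
\]
with $Z_1,Z_2$ independent standard normal. Yet the alternatives $\theta=(0,n^{-1/10})$ are contiguous to $\theta_0$. The two rates, which agree in \cite{HL14}, can therefore differ as soon as two ranks are lost. The exact rate is not, in general, given by the flattest direction of the Kullback--Leibler divergence.

\subsection{A quadratic expansion}\label{quadratic}

The next two examples belong to class (b) and share a computation. Write $\Gn=\sqrt n(P_n-P)$. On a complex neighbourhood of $\Theta_0$, we have $|u_\theta|\le B\in L^4$, and $\Gn u_\theta$ is holomorphic and uniformly $O_P(1)$, as in Section~\ref{expansions}.

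In both examples we write the local parameters as powers of a scale $\varrho=\varrho(\theta)$ times bounded quantities, where $\varrho\to0$ as $d_0\to0$. Let $u^*_\theta$ be the Taylor polynomial of $u_\theta$ of degree $l$ in $\varrho$. Cauchy's estimates give, uniformly near $\Theta_0$,
\begin{equation}\label{cauchy}
|u_\theta-u^*_\theta|\le CB\varrho^{l+1},\qquad \Gn(u_\theta-u_\theta^*)=O_P(\varrho^{l+1}).
\end{equation}
Suppose that $u_\theta^*$ lies in a fixed finite-dimensional space $\mathcal V\subset L^4$ of centred functions, and that $\nu_\theta:=\|u^*_\theta\|_2\ge c\varrho^l$. Then (\ref{log}), with $K=3$, gives
\begin{equation}\label{quad}
nP_n\ell_\theta=\sqrt n\,\Gn u_\theta-\tfrac n2P_nu_\theta^2+O_P(n\nu_\theta^3).
\end{equation}
At $\theta=\hat\theta_n$, the left-hand side is nonnegative. By consistency, the right-hand side is $O_P(\sqrt n\nu_\theta)-n\nu_\theta^2\{1/2+o_P(1)\}$. Hence
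\begin{equation}\label{tight}
\nu_{\hat\theta_n}=O_P(n^{-1/2}),\qquad \varrho(\hat\theta_n)=O_P(n^{-1/(2l)}).
\end{equation}

\subsection{The multivariate extended skew-normal family}

Let $\phi(\cdot;\Omega)$ be the $N_k(0,\Omega)$ density. The extended skew-normal densities (see Azzalini and Capitanio \cite{AC14}) can be written as
\[
p_\theta(x)=\frac{\phi(x-\xi;\Omega)}{\Phi(\tau)}\,
\Phi\!\left(\frac{\tau+\delta'\Omega^{-1}(x-\xi)}{(1-\delta'\Omega^{-1}\delta)^{1/2}}\right).
\]
Let $(\xi,\Omega,\delta)$ range over a compact semialgebraic neighbourhood of $(0,I_k,0)$ on which $\Omega-\delta\delta'$ is positive definite. Let $\tau$ range over a compact interval $\mathcal J$; the case $\mathcal J=\{0\}$ is the multivariate skew-normal family. Take $P=N_k(0,I_k)$.

Put $\zeta_j=(\log\Phi)^{(j)}$. Sampford \cite{S53} proved that $-1<\zeta_2<0$ and $\zeta_3>0$. The cumulant generating function of $p_\theta$ is
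\[
\xi't+t'\Omega t/2+\log\Phi(\tau+\delta't)-\log\Phi(\tau).
\]
Its cubic term vanishes only if $\delta=0$, so $\Theta_0=\{(0,I_k,0)\}\times\mathcal J$. Its quadratic growth along rays is $\{t'\Omega t-\min(\delta't,0)^2\}/2$, which identifies $\delta$.

The model is in class (b). Indeed, $\Lambda\le C(1+|x|^2)$. Since $|\Phi(z)|\le\exp\{(\operatorname{Im}z)^2/2\}$, we also have $|u_\theta|\le C\exp(\eta|x|^2)$, for any given $\eta>0$, on a small enough complex neighbourhood of $\Theta_0$. Theorem~\ref{main} thus applies to $\psi=\delta$. Here the limit can be computed.

Replace $(\xi,\Omega)$ by the mean $\mu=\xi+\zeta_1(\tau)\delta$ and the covariance $\Sigma=\Omega+\zeta_2(\tau)\delta\delta'$. Put $b=(\mu,\Sigma-I_k)$ and $\varrho=\max(|b|^{1/3},|\delta|)$, so that $b$ has weight three and $\delta$ has weight one. We have
\[
P\bigl\{(1+u_\theta)e^{t'X-|t|^2/2}\bigr\}
=\exp\Bigl\{\mu't+\tfrac12t'(\Sigma-I_k)t+\sum_{j\ge3}\zeta_j(\tau)(\delta't)^j/j!\Bigr\}.
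\]
The same transform is injective on $L^2$ and sends the Hermite polynomial $H_j(x;\delta):=|\delta|^jH_j(\delta'x/|\delta|)$ to $(\delta't)^j$. Comparing Taylor coefficients gives
\[
u_\theta=\Bigl[\mu'x+\tfrac12\operatorname{tr}\{(\Sigma-I_k)(xx'-I_k)\}+\frac{\zeta_3(\tau)}6H_3(x;\delta)\Bigr]+\frac{\zeta_4(\tau)}{24}H_4(x;\delta)+O(\varrho^5),
\]
with a remainder as in (\ref{cauchy}). Section~\ref{quadratic} applies with $l=3$ and with $u_\theta^*$ equal to the bracket, so $\varrho(\hat\theta_n)=O_P(n^{-1/6})$.

Set $w=n^{1/6}\zeta_3(\tau)^{1/3}\delta$, $\kappa=\zeta_4/\zeta_3^{4/3}$ and $\cT_{j,n}(w)=\Gn H_j(\cdot;w)$. Hermite polynomials of different degrees are orthogonal, and $\|H_3(\cdot;\delta)\|_2^2=6|\delta|^6$. Thus (\ref{quad}) becomes, uniformly for $\varrho\le Cn^{-1/6}$,
\begin{equation}\label{esn}
nP_n\ell_\theta=S_n(b)+\frac{\cT_{3,n}(w)}6-\frac{|w|^6}{12}+n^{-1/6}\,\frac{\kappa(\tau)\cT_{4,n}(w)}{24}+O_P(n^{-1/3}),
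\end{equation}
where $S_n$ depends on the parameter through $b$ only.

The polynomials $\cT_{3,n}$ and $\cT_{4,n}$ converge jointly to independent centred Gaussian polynomials $\cT_3$ and $\cT_4$, with $\operatorname{Cov}(\cT_j(w),\cT_j(\tilde w))=j!(w'\tilde w)^j$. The increments of $\cT_3$ have positive variance. By Lemma~2.6 of Kim and Pollard \cite{KP90}, the function $\cT_3(w)/6-|w|^6/12$ therefore has an almost surely unique maximizer $w^*$. It is nonzero, and maximizing along rays shows that
\begin{equation}\label{wstar}
w^*=\cT_3(e^*)^{1/3}e^*,\qquad e^*=\operatorname*{arg\,max}_{|e|=1}\cT_3(e).
\end{equation}

Varying $w$ alone in (\ref{esn}) and using the argmax theorem, we get $\hat w_n\Rightarrow w^*$, jointly with $\cT_{4,n}$. Varying $\tau$ alone, with $b$ and $w$ fixed, shows that $\hat\tau_n$ maximizes $\kappa(\tau)\cT_{4,n}(\hat w_n)$ up to $O_P(n^{-1/6})$. Given $\cT_3$, the variable $\cT_4(w^*)$ is centred normal with positive variance. This proves the following.

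\begin{theorem}\label{thmesn}
Suppose that $\kappa$ has a unique maximizer $\tau_+$ and a unique minimizer $\tau_-$ on $\mathcal J$. Under $N_k(0,I_k)$,
\[
(n^{1/6}\hat\delta_n,\hat\tau_n)\Rightarrow\bigl(\zeta_3(\tau^*)^{-1/3}w^*,\ \tau^*\bigr),
\]
where $w^*$ is given by \textup{(\ref{wstar})}, and $\tau^*$ is independent of $w^*$ and equals $\tau_+$ or $\tau_-$ with probability $1/2$ each.
\end{theorem}

For $\mathcal J=\{0\}$, the corresponding likelihood ratio test is studied in \cite{ABS20}. When $\tau$ is free, the limit of (\ref{esn}) involves neither $\tau$ nor $\cT_4$. Nevertheless, the sign of the sample kurtosis in the fitted direction decides between $\tau_+$ and $\tau_-$, and so fixes the scale of $\hat\delta_n$.

\subsection{Overfitted Gaussian location--scale mixtures}

Let $p_\theta(x)=\sum_{j=1}^Nw_j\phi(x-\mu_j;\Sigma_j)$ on $\R^k$, with mixing measure $\Gamma_\theta$. The pairs $(\mu_j,\Sigma_j)$ range over a compact semialgebraic set $\Xi$ on which $\Sigma$ is positive definite. As in \cite{HN16}, the weights are bounded below by some $w_*>0$. The true mixing measure $\Gamma_0$ has $N_0<N$ distinct atoms in the interior of $\Xi$, with weights $w_i^0$ and component densities $\phi_i$.

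Put $\bar r=2(N-N_0+1)$. Let $(x_j,\pi_j)$ be the nodes and weights of the Gauss--Hermite rule with $\bar r/2$ points for $N(0,1)$. We assume that $w_*\le\min_iw_i^0\min_j\pi_j$.

Let $\psi(\theta)=W_1(\Gamma_\theta,\Gamma_0)$ be the Wasserstein distance, a continuous semialgebraic function. Mixing measures are identifiable \cite{YS68}, so $\psi$ is admissible and vanishes only on $\Theta_0$. At a point of $\Theta_0$, every component equals a true one. Therefore $|u_\theta|\le C\exp(\eta|x|^2)$ on small complex neighbourhoods of $\Theta_0$. Also $\Lambda\le C(1+|x|^2)$, so the model is in class (b). Case (i) of Theorem~\ref{main} holds, and it only remains to find $r$.

Near $\Theta_0$, the fitted components form $N_0$ clusters around the true ones, each of size at most $\bar r/2$. Let $(a_j,S_j)$ be the deviation of $(\mu_j,\Sigma_j)$ from the true atom of its cluster. Put $\varrho=\max_j\max(|a_j|,|S_j|^{1/2})$, so that $a_j$ has weight one and $S_j$ has weight two. Define coefficients $c_{i,\alpha}$, indexed by multi-indices $\alpha$, by
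\[
\sum_{j\text{ in cluster }i}w_j\exp(a_j't+t'S_jt/2)-w_i^0=\sum_\alpha c_{i,\alpha}t^\alpha .
\]
By the heat equation, the Taylor polynomial of $u_\theta$ of degree $\bar r$ in $\varrho$ is
\[
u^*_\theta=\sum_i\sum_{|\alpha|\le\bar r}c_{i,\alpha}h_{i,\alpha},\qquad h_{i,\alpha}=(-\partial_x)^\alpha\phi_i/p_{\theta_0}.
\]
It is centred because $\sum_ic_{i,0}=0$. The $h_{i,\alpha}$ have polynomial growth. They are linearly independent, since distinct Gaussian densities are linearly independent over the polynomials. Hence $\nu_\theta$ is comparable to the largest of these $|c_{i,\alpha}|$.

Zhang and Zhang \cite[Theorem~2.2]{ZZ26} prove the following rigidity property. If $w_1,\ldots,w_l>0$ and the coefficients of $t,\ldots,t^{2l}$ in $\sum_{j\le l}w_j\exp(a_jt+b_jt^2)$ vanish, with $a_j,b_j$ real, then all $a_j$ and $b_j$ are zero. (The case $l=1$ is immediate.) Apply this in each cluster, along every line through the origin of $\R^k$. By homogeneity and compactness, $\nu_\theta\ge c\varrho^{\bar r}$. So Section~\ref{quadratic} applies with $l=\bar r$. Since $\psi\le C(\varrho+\nu_\theta)$, (\ref{tight}) gives $r\ge1/(2\bar r)$.

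For the converse, let $Z_n\in\mathcal V$ represent the linear form $\Gn$ on $\mathcal V$. It is asymptotically standard normal in $\mathcal V$. By (\ref{cauchy}) and (\ref{quad}), uniformly for $\nu_\theta\le Cn^{-1/2}$,
\begin{equation}\label{proj}
2nP_n\ell_\theta=\|Z_n\|_2^2-\|Z_n-\sqrt n\,u^*_\theta\|_2^2+o_P(1).
\end{equation}
Let $c^*$ be the coefficient of $t_1^{\bar r}$ in the first cluster, and let $h^*$ be the corresponding $h_{1,\alpha}$. With $e$ the first coordinate vector, split the first true component by taking $w_j=w_1^0\pi_j$, $a_j=\sigma x_je$ and $S_j=-\sigma^2ee'$. The quadrature rule is exact up to degree $\bar r-1$ and underestimates the moment of order $\bar r$. As in \cite{ZZ26}, all coefficients of $u_\theta^*$ then vanish except $c^*$, which is a negative multiple of $\sigma^{\bar r}$.

Thus $\sqrt n\,u_\theta^*=-h^*$ is attainable for large $n$. On the event $\|Z_n+h^*\|_2\le\eta$, (\ref{proj}) forces $\|\sqrt n\,u^*_{\hat\theta_n}+h^*\|_2\le2\eta+o_P(1)$. Taking $\eta$ small, we obtain
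\begin{equation}\label{neg}
\liminf_n\Pr\{\sqrt n\,c^*(\hat\theta_n)\le-1/2\}>0 .
\end{equation}

Suppose that $r>1/(2\bar r)$. Since the weights are bounded below, $n^{1/(2\bar r)}a_j\to0$ in probability at the MLE. Meanwhile $\tilde b_j:=n^{1/\bar r}e'S_je/2=O_P(1)$ by (\ref{tight}). In the first cluster, $n^{l/\bar r}$ times the coefficient of $t_1^{2l}$ is therefore
\[
\sum_jw_j\tilde b_j^{\,l}/l!+o_P(1)\qquad(l\ge1).
\]
If $\bar r=4$, the case $l=2$ gives $\sqrt n\,c^*\ge-o_P(1)$. If $\bar r>4$, the coefficient of $t_1^4$ is $O_P(n^{-1/2})$, so the case $l=2$ gives $\tilde b_j\to0$ in that cluster. The case $l=\bar r/2$ then gives $\sqrt n\,c^*\to0$. Both conclusions contradict (\ref{neg}), and we have the following result.

\begin{theorem}\label{thmmix}
In this mixture model, for every dimension $k$ and all $N>N_0$,
\[
n^{1/\{4(N-N_0+1)\}}\,W_1(\Gamma_{\hat\theta_n},\Gamma_0)\Rightarrow L,\qquad \Pr(L>0)>0 .
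\]
\end{theorem}

The results of \cite{HN16,ZZ26} give an upper bound of order $(\log n/n)^{1/\{4(N-N_0+1)\}}$ for the MLE. Theorem~\ref{thmmix} removes the logarithm, shows that the rate is exact at the fixed truth, and adds a limit law. Theorem~\ref{conf} then yields Wasserstein confidence balls: its proof applies unchanged, by the triangle inequality, with $W_1$ distances between fitted mixing measures in place of $|\hat\psi_{b,i}-\psi(\hat\theta_n)|$.

\section{Some concluding remarks}\label{sec6}

\subsection{Reading the rate from the resolution}

The proof gives a finite list of candidates for $r$. At each use of (S2), add $|\psi-\psi_0|^2$ to the functions made monomial, unless it vanishes identically on the cube. Let $\nu_i$ be its exponents, and put $\nu_J=\sum_{i\in J}\nu_i$. Along the branch (\ref{diag}), this function is either zero or of exact order $\eps^{\nu_J/\alpha_J}$. Since $\eps=n^{-1/2}$,
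\[
r=\frac{\nu_J}{4\alpha_J}
\]
for one of finitely many cubes and index sets. In the example that opens Section~\ref{sec3}, with $\psi=\delta$, we have $\nu_J=2$ and $\alpha_J=k$. The rates of \cite{HL14} correspond to $k=2,3,4$.

Which candidate occurs depends on which branches are maximizing, and we do not claim a closed formula in general. As Theorem~\ref{thmmix} illustrates, it is not always necessary to compute a resolution. Matching bounds on the order of the error are enough to identify $r$, and convergence in law then follows from Theorem~\ref{main}.

\subsection{The scope of the results}

Some condition like \ref{A1} is necessary. The family $N(\operatorname{sign}(\theta)e^{-1/|\theta|},1)$ is identifiable and infinitely differentiable, but its MLE converges at rate $\log n$ at $\theta_0=0$. Compactness and the moment conditions are also real restrictions. For instance, our assumptions exclude Gaussian mixtures in which a component of vanishing weight may have a variance larger than all the true ones.

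All our statements are for a fixed distribution $P$. The expansion (\ref{exp}) persists under contiguous alternatives, because its remainder does, but the coverage in Theorem~\ref{conf} is not claimed to be uniform in $P$. The example of Section~\ref{toy} shows that estimation near a singular point can be harder than estimation at the point itself. A uniform theory would have to account for this difference.

\begin{thebibliography}{99}
\bibitem{ABS20} Amengual, D., Bei, X. and Sentana, E. (2020). Hypothesis tests with a repeatedly singular information matrix. CEMFI Working Paper 2002.
\bibitem{A85} Azzalini, A. (1985). A class of distributions which includes the normal ones. \textit{Scand. J. Stat.} \textbf{12} 171--178.
\bibitem{AC03} Azzalini, A. and Capitanio, A. (2003). Distributions generated by perturbation of symmetry with emphasis on a multivariate skew $t$-distribution. \textit{J. R. Stat. Soc. Ser. B} \textbf{65} 367--389.
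\bibitem{AC14} Azzalini, A. and Capitanio, A. (2014). \textit{The Skew-Normal and Related Families}. Cambridge Univ. Press.
\bibitem{BPR99} Bertail, P., Politis, D.N. and Romano, J.P. (1999). On subsampling estimators with unknown rate of convergence. \textit{J. Amer. Statist. Assoc.} \textbf{94} 569--579.
\bibitem{BM88} Bierstone, E. and Milman, P.D. (1988). Semianalytic and subanalytic sets. \textit{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{67} 5--42.
\bibitem{BDL11} Bolte, J., Daniilidis, A. and Lewis, A.S. (2011). Generic optimality conditions for semialgebraic convex programs. \textit{Math. Oper. Res.} \textbf{36} 55--70.
\bibitem{CHKS06} Catanese, F., Ho\c sten, S., Khetan, A. and Sturmfels, B. (2006). The maximum likelihood degree. \textit{Amer. J. Math.} \textbf{128} 671--697.
\bibitem{Ch95} Chen, J. (1995). Optimal rate of convergence for finite mixture models. \textit{Ann. Statist.} \textbf{23} 221--233.
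\bibitem{C05} Chiogna, M. (2005). A note on the asymptotic distribution of the maximum likelihood estimator for the scalar skew-normal distribution. \textit{Stat. Methods Appl.} \textbf{14} 331--341.
\bibitem{DG99} Dacunha-Castelle, D. and Gassiat, E. (1999). Testing the order of a model using locally conic parametrization: Population mixtures and stationary ARMA processes. \textit{Ann. Statist.} \textbf{27} 1178--1209.
\bibitem{D09} Drton, M. (2009). Likelihood ratio tests and singularities. \textit{Ann. Statist.} \textbf{37} 979--1012.
\bibitem{F67} Frisch, J. (1967). Points de platitude d'un morphisme d'espaces analytiques complexes. \textit{Invent. Math.} \textbf{4} 118--138.
\bibitem{GP74} Guillemin, V. and Pollack, A. (1974). \textit{Differential Topology}. Prentice-Hall.
\bibitem{HL12} Hallin, M. and Ley, C. (2012). Skew-symmetric distributions and Fisher information -- a tale of two densities. \textit{Bernoulli} \textbf{18} 747--763.
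\bibitem{HL14} Hallin, M. and Ley, C. (2014). Skew-symmetric distributions and Fisher information: The double sin of the skew-normal. \textit{Bernoulli} \textbf{20} 1432--1453.
\bibitem{HN16} Ho, N. and Nguyen, X. (2016). Convergence rates of parameter estimation for some weakly identifiable finite mixtures. \textit{Ann. Statist.} \textbf{44} 2726--2755.
\bibitem{HN19} Ho, N. and Nguyen, X. (2019). Singularity structures and impacts on parameter estimation in finite mixtures of distributions. \textit{SIAM J. Math. Data Sci.} \textbf{1} 730--758.
\bibitem{KP90} Kim, J. and Pollard, D. (1990). Cube root asymptotics. \textit{Ann. Statist.} \textbf{18} 191--219.
\bibitem{LPRH26} Le, D., Pham, T., Rinaldo, A. and Ho, N. (2026). Weak limits of parameter estimation in strongly identifiable mixture models. arXiv:2610.25857.
\bibitem{LP10} Ley, C. and Paindaveine, D. (2010). On the singularity of multivariate skew-symmetric models. \textit{J. Multivariate Anal.} \textbf{101} 1434--1444.
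\bibitem{LS03} Liu, X. and Shao, Y. (2003). Asymptotics for likelihood ratio tests under loss of identifiability. \textit{Ann. Statist.} \textbf{31} 807--832.
\bibitem{MRW22} Maxim, L.G., Rodriguez, J.I. and Wang, B. (2022). A Morse theoretic approach to non-isolated singularities and applications to optimization. \textit{J. Pure Appl. Algebra} \textbf{226} 106865.
\bibitem{Ro00} Rotnitzky, A., Cox, D.R., Bottai, M. and Robins, J. (2000). Likelihood-based inference with singular information matrix. \textit{Bernoulli} \textbf{6} 243--284.
\bibitem{S53} Sampford, M.R. (1953). Some inequalities on Mill's ratio and related functions. \textit{Ann. Math. Statist.} \textbf{24} 130--132.
\bibitem{W09} Watanabe, S. (2009). \textit{Algebraic Geometry and Statistical Learning Theory}. Cambridge Univ. Press.
\bibitem{YS68} Yakowitz, S.J. and Spragins, J.D. (1968). On the identifiability of finite mixtures. \textit{Ann. Math. Statist.} \textbf{39} 209--214.
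\bibitem{ZZ26} Zhang, Y. and Zhang, Q. (2026). Solving the Ho--Nguyen conjecture for Gaussian mixtures: Applications to mixtures of experts. arXiv:2610.27265.
\end{thebibliography}

\end{document}
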